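\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ocal}{\mathcal{O}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Density of integral points on moduli of local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over a fixed number field, the integral points on the moduli of $\SL_r$-local systems on a closed surface are dense in the complex analytic topology. In rank two, allowing boundary, we prove that over a suitable number field no proper subvariety generates the integral points under the mapping class group.
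\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{\unskip}
This paper studies how many integral points a moduli space of local systems acquires over a fixed number field. Let $\Sigma$ be a closed oriented surface of genus $g\geq2$, let $r\geq2$, and let $\Rep=\Hom(\pi_1\Sigma,\SL_r)$ be the representation variety. Its quotient by conjugation is the moduli space of $\SL_r$-local systems on $\Sigma$. Number fields will be subfields of $\C$, and $\Ocal_K$ denotes the ring of integers of $K$. Our first result is the following.

\begin{theorem}\label{theorem1}
Let $K_0\subset\R$ be a number field with at least $4r^2+1$ complex places, and let $K=K_0(\sqrt{-1})$. Then every representation $\pi_1\Sigma\to\SL_r(\C)$ is a limit, in the analytic topology, of representations $\pi_1\Sigma\to\SL_r(\Ocal_K)$.
\end{theorem}

For instance, $K_0=\Q(2^{1/(8r^2+3)})$ serves for all genera at once. Coccia and Litt \cite{cl} conjectured that integral points on character varieties become \emph{Zariski} dense over some number field, and proved this in rank two. For $\SL_r$ and algebraic curves, with quasi-unipotent monodromy at any punctures, it was recently proved in every rank \cite{openai}. For closed surfaces, Theorem \ref{theorem1} strengthens Zariski density to analytic density.

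Our second result takes the mapping class group into account. Let now $\Sigma$ have genus $g\geq0$ and $n\geq0$ boundary curves, with $3g+n-3>0$. Let $X_k$ be the moduli space of $\SL_2$-local systems on $\Sigma$ with boundary traces $k=(k_1,\dots,k_n)$, and let $\Gamma$ be the pure mapping class group. For $k\in\Z^n$, Whang \cite{whang} found a proper closed subvariety $Z\subset X_k$ with $X_k(\Z)\subseteq\Gamma\cdot Z$, and proved the same for imaginary quadratic integers. He pointed out that his method is confined to these rings, since it relies on their discreteness in $\C$. We show that the conclusion itself fails over larger fields.

\begin{theorem}\label{theorem2}
Let $k_1,\dots,k_n$ be algebraic integers, with $(g,n,k)\neq(1,1,2)$. There is a number field $K$ such that, for every proper closed subvariety $Z$ of $X_k$,
$$X_k(\Ocal_K)\not\subseteq\Gamma\cdot Z.$$
\end{theorem}

Equivalently, every set of representatives for the $\Gamma$-orbits in $X_k(\Ocal_K)$ is Zariski dense. In particular, outside the degenerate locus of \cite{whang} there are infinitely many orbits. The density theorem of \cite{cl} gives no information on this question, since it is proved by exhibiting a single dense orbit. The closest earlier work that we know is that of Baldi and Lam \cite{bl}. They obtain infinitely many orbits on the Teichm\"uller component of the four-punctured sphere over every real ring of $S$-integers other than $\Z$.

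\subsection{Main results}
We now outline the paper. Section \ref{sect:2} fixes notation and states the results that we quote. Both theorems come from one operation: an integral local system remains integral when it is cut along a simple closed curve and reglued by a unit commuting with the monodromy. Dehn twists use only the powers of the monodromy, and over a large field there are many more units. Bending by units has been used to construct Zariski dense surface subgroups of lattices; see \cite{audibert}, \cite{zshornack} and the references there.

In Section \ref{sect:3}, we prove Theorem \ref{theorem1}. We first deduce from a transcendence theorem of Waldschmidt that twists by units approximate Goldman's twist flows, whatever the monodromy may be. We then show that these flows generically span the tangent space of the moduli space. The argument also gives a real version.

\begin{theorem}\label{theorem3}
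Let $\Sigma$ be closed of genus $g\geq2$, and let $r\geq2$. There is a number field $K\subset\R$ such that every absolutely irreducible representation $\pi_1\Sigma\to\SL_r(\R)$ is a limit of representations $\pi_1\Sigma\to\SL_r(\Ocal_K)$.
\end{theorem}

Thus one arithmetic group contains a dense subset of the Hitchin component. The density of \emph{rational} points in that component follows from \cite{rbc}. Audibert and Zshornack \cite{az} gave a proof of it by twist flows, and we use the flows in the same way.

In Section \ref{sect:4}, we prove Theorem \ref{theorem2}. Analytic density does not suffice here, because $\Gamma\cdot Z$ can itself be dense. We write an equation of $Z$ as a linear combination of traces of multicurves. We then construct an integral point such that, after any change of marking, one term dominates all the others at some archimedean place. The number of terms depends on $Z$, but the number of places may not. We overcome this by observing that the images of any number of multicurves under a mapping class depend on boundedly many parameters.

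\subsection{Diophantine remarks}
In \cite[Section 1.3]{whang}, Whang asks of a log Calabi-Yau variety with a group action whether its integral points are generated from a proper closed subset, and whether its nondegenerate integral points are finitely generated. He calls a positive answer \emph{arithmeticity}. Theorem \ref{theorem2} shows that for $X_k$ both properties are lost after a finite extension of the ground field. This separates $X_k$ from tori and abelian varieties, for which the theorems of Dirichlet and Mordell--Weil hold over every number field.

Neither Theorem \ref{theorem1} nor Theorem \ref{theorem2} can hold with $K$ rational or imaginary quadratic, but we do not determine the smallest possible fields. We also do not prove approximation at finite places, and Whang's questions for $\Z$-points in higher rank remain open.

\section{Background}\label{sect:2}
\subsection{Twists}
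A \emph{curve} on $\Sigma$ will mean a simple closed curve which is neither contractible nor parallel to the boundary. Let $\Ocal$ be a subring of $\C$, and view $\rho:\pi_1\Sigma\to\SL_r(\Ocal)$ as a local system. Let $\alpha\in\pi_1\Sigma$ represent a curve $a$, and let $z\in\SL_r(\Ocal)$ commute with $\rho(\alpha)$. Cutting along $a$ and regluing by $z$ gives the \emph{twist} $\rho^z$. If $a$ is separating, this conjugates $\rho$ by $z$ on one side. Otherwise it multiplies by $z$ the image of the stable letter of the corresponding HNN extension. The twist takes values in $\SL_r(\Ocal)$ and has the same boundary traces as $\rho$. Twists along disjoint curves may be performed simultaneously.

For $j\geq1$ and $s\in\C$, let $\Phi_{\alpha,j}^s(\rho)$ be the twist of $\rho$ by $\exp(sx)$, where $x$ is the traceless part of $\rho(\alpha)^j$.

\begin{fact}\label{goldman}
Let $\Sigma$ be closed of genus $g\geq2$.
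\begin{enumerate}
\item The complex variety $\Rep$ is irreducible \cite{rbc}.
\item At an irreducible $\rho$ it is smooth, with tangent space $Z^1(\pi_1\Sigma,\Ad\rho)$, and the cup product is a symplectic form on $H^1(\pi_1\Sigma,\Ad\rho)$ \cite{goldman1}.
\item Under this form, the class of $\frac{d}{ds}\Phi^s_{\alpha,j}(\rho)|_{s=0}$ is dual to a nonzero multiple of the differential of $\rho\mapsto\tr\rho(\alpha)^j$ \cite{goldman2}.
\end{enumerate}
\end{fact}

\subsection{Arithmetic}
We use two theorems from number theory.

\begin{theorem}[{Waldschmidt \cite[Theorem 1.16]{waldschmidt}}]\label{wald}
Let $M$ be an $m\times l$ matrix whose entries are logarithms of algebraic numbers. Suppose that $t^{T}Ms\neq0$ for all nonzero $t\in\Z^m$ and $s\in\Z^l$. Then $M$ has rank at least $ml/(m+l)$.
\end{theorem}

\begin{theorem}[{Moret-Bailly \cite[Th\'eor\`eme 1.3]{mb}}]\label{mbthm}
Let $K_0\subset\R$ be a number field other than $\Q$. Let $V$ be an integral affine scheme of finite type, surjective over $\operatorname{Spec}\Ocal_{K_0}$, with geometrically irreducible generic fibre. Then every nonempty open set of smooth points in $V(\R)$ contains a point of $V(\Ocal_K)$, for some number field $K$ with $K_0\subseteq K\subset\R$.
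\end{theorem}

\subsection{Dehn--Thurston coordinates}\label{sect:dt}
We refer to \cite{flp} and \cite{ph} for this subsection. A \emph{multicurve} is an isotopy class of finite, possibly empty, unions of disjoint curves. Put $d=3g+n-3$, and fix a pants decomposition $P=a_1\sqcup\dots\sqcup a_d$. Thicken each $a_j$ to an annulus, and mark a short interval, the \emph{window}, on each of its boundary circles. A multicurve $w$ is determined by its coordinates $(m,t)\in\Z^d\times\Z^d$, where $m_j=i(w,a_j)$. It has a standard representative which meets each boundary circle of the $j$-th annulus in $m_j$ points of the window, numbered $1,\dots,m_j$, and has the following form.
\begin{enumerate}
\item[(D1)] In each pair of pants, $w$ consists of parallel copies of standard \emph{arcs}. A standard arc either joins two different circles, or joins a circle to itself going around another one. The copies of a given oriented standard arc start at an interval of positions $u$ and end at the positions $c\pm u$. The sign is fixed, while $c$ and the ends of the interval are Lipschitz functions of $m$.
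\item[(D2)] If $m_j>0$, then $w$ crosses the $j$-th annulus in $m_j$ \emph{strands}. The strand starting at position $u$ on the left is a fixed transversal followed by $\tau$ turns around $a_j$. It ends at position $u+t_j-\tau m_j$, and $\tau$ is the integer for which this lies in $[1,m_j]$. Thus $|\tau-t_j/m_j|<1$, and the numbers $\tau$ sum to $t_j$. If $m_j=0$, then $w$ contains $t_j\geq0$ copies of $a_j$.
\end{enumerate}
The coordinates extend to measured laminations. The intersection number with a fixed multicurve is a piecewise linear function of them, with finitely many pieces. There are curves $c_1,\dots,c_h$ whose intersection numbers with a measured lamination determine it.

In rank two, $\tr_w$ denotes the product of the traces along the components of $w$. The variety $X_k$ is irreducible, and the functions $\tr_w$ span its coordinate ring; see \cite[Section 2.2]{whang}.

\section{Analytic density}\label{sect:3}
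In this section $\Sigma$ is closed of genus $g\geq2$.

\subsection{Density of units}
Density theorems of the following kind go back to Waldschmidt and Roy \cite{roy}. We give a proof because we need a hypothesis which involves $E$ only through its degree.

\begin{lemma}\label{units}
Let $K_0\subset\R$ have at least $m^2+1$ complex places, and let $E/K_0$ be a field extension of degree $m$. Put $E_\R=E\otimes_{K_0}\R$. Then the closure of $\Ocal_E^\times$ in $E_\R^\times$ contains the identity component $\exp(E_\R)$.
\end{lemma}

\begin{proof}
Let $\sigma_1,\dots,\sigma_m:E\to\overline\Q$ be the $K_0$-embeddings. Put $c=m^2+1$, and choose automorphisms $\tau_1,\dots,\tau_c$ of $\overline\Q$ inducing distinct complex places of $K_0$. The embeddings $\tau_j\sigma_i$ define distinct archimedean places of $E$, and they omit the places above $K_0\subset\R$. By Dirichlet's theorem, the map
$$\Ocal_E^\times\otimes\R\to M_{m\times c}(\R),\qquad u\mapsto(\log|\tau_j\sigma_i(u)|)_{i,j}$$
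is surjective.

For a real polynomial $f$ of degree at most $c-m$, form the matrix whose rows are the coefficient vectors of $f,xf,\dots,x^{m-1}f$. These matrices form a space of dimension $c-m+1$ whose nonzero elements all have rank $m$. Lift this space to $\Ocal_E^\times\otimes\R$. The rank condition is open on the Grassmannian, so it also holds for a nearby rational subspace. We obtain a free abelian group $U\subset\Ocal_E^\times$ of rank $m^2-m+2$ such that $\sigma_1(u),\dots,\sigma_m(u)$ are multiplicatively independent for every $u\neq1$ in $U$. Passing to squares, we may assume $U\subset\exp(E_\R)$.

Suppose that $\Lambda=\exp^{-1}(U)$ is not dense in $E_\R$. Then a nonzero real linear form $\xi$ maps $\Lambda$ into $\Z$. Choose a subgroup $\Lambda_0\subseteq\Lambda$ which maps isomorphically onto $U$. The group $\Lambda_0\cap\ker\xi$ contains $l=m^2-m+1$ elements $x_1,\dots,x_l$ which are independent over $\Z$. Extend each $\sigma_i$ to a map $E_\R\to\C$, and consider $M=(\sigma_i(x_j))$. Its entries are logarithms of algebraic numbers, and its rank is at most $m-1$ since the $x_j$ lie in a hyperplane.

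For nonzero $t\in\Z^m$ and $s\in\Z^l$, the unit $u=\exp(\sum s_jx_j)$ is not $1$, so
$$\exp(t^TMs)=\prod_i\sigma_i(u)^{t_i}\neq1.$$
By Theorem \ref{wald}, the rank of $M$ is at least $ml/(m+l)$. This exceeds $m-1$ because $l>m(m-1)$, a contradiction.
\end{proof}

For the rest of the section, let $K_0\subset\R$ have at least $4r^2+1$ complex places, and let $(K,F)$ be either $(K_0,\R)$ or $(K_0(\sqrt{-1}),\C)$. Then $K\otimes_{K_0}\R=F$, and $\Ocal_K$ is dense in $F$. By considering elementary matrices, we see that $\SL_r(\Ocal_K)$ is dense in $\SL_r(F)$.

\begin{proposition}\label{centralizer}
Let $A\in\SL_r(\Ocal_K)$, and let $x\in F[A]$ be traceless. Then $\exp(x)$ is a limit of elements of $\SL_r(\Ocal_K)$ which commute with $A$.
\end{proposition}

\begin{proof}
Write $K[A]=E\oplus\mathfrak n$, where $\mathfrak n$ is the nilradical and $E$ is generated by the semisimple part of $A$. Thus $E$ is a product of fields of degree at most $2r$ over $K_0$. Let $\Ocal=K[A]\cap M_r(\Ocal_K)$, and let $H$ be the closure of $\Ocal^\times$ in the unit group of $F[A]=K[A]\otimes_{K_0}\R$.

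The units of the order $\Ocal\cap E$ have finite index in those of the maximal order of $E$. So $H$ contains $\exp(E\otimes_{K_0}\R)$, by Lemma \ref{units}. It also contains $1+\mathfrak n\otimes_{K_0}\R$, since $\Ocal_K$ is dense in $F$. Hence $H$ contains $\exp(F[A])$. If $u\in\Ocal^\times$ tends to $\exp(x/r)$, then $u^r/\det u$ lies in $\SL_r(\Ocal_K)$ and tends to $\exp(x)$.
\end{proof}

\subsection{Twist flows}
Let $\Rep^\circ$ be the set of irreducible $\rho$ at which the differentials of the functions $\tr\rho(\alpha)^j$, for $\alpha$ representing a curve and $j\geq1$, span the dual of $H^1(\pi_1\Sigma,\Ad\rho)$. It is Zariski open in $\Rep$ and defined over $\Q$. Let $Y$ be the closure of $\Rep(\Ocal_K)$ in $\Rep(F)$.

\begin{proposition}\label{clopen}
The set $Y\cap\Rep^\circ(F)$ is a union of connected components of $\Rep^\circ(F)$.
\end{proposition}

\begin{proof}
For $s\in F$, the map $\Phi^s_{\alpha,j}$ is continuous on $\Rep(F)$. By Proposition \ref{centralizer} it sends $\Rep(\Ocal_K)$ into $Y$, so it preserves $Y$. Conjugation by $\SL_r(F)$ also preserves $Y$.

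Let $\rho\in Y\cap\Rep^\circ(F)$. By Fact \ref{goldman}, there are flows $\Phi_1,\dots,\Phi_N$ of the above form whose derivatives at $\rho$ span $H^1(\pi_1\Sigma,\Ad\rho)$. The map
$$\SL_r(F)\times F^N\to\Rep(F),\qquad(u,s)\mapsto u\,\bigl(\Phi_1^{s_1}\circ\dots\circ\Phi_N^{s_N}(\rho)\bigr)\,u^{-1}$$
is then a submersion at $(1,0)$, and its image lies in $Y$. Hence $Y\cap\Rep^\circ(F)$ is open, as well as closed, in $\Rep^\circ(F)$.
\end{proof}

\subsection{Generic handles}
It remains to find a point of $Y$ in $\Rep^\circ$. For Hitchin representations and $g\geq3$, infinitesimal rigidity with respect to simple closed curves is due to Bridgeman, Canary and Labourie \cite{bcl}. We need a criterion which applies in genus two, and to representations factoring through a free group. We write $[A,B]=ABA^{-1}B^{-1}$.

\begin{definition}
A pair $(A,B)\in\SL_r(\C)^2$, with $C=[A,B]$, is \emph{generic} if:
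\begin{enumerate}
\item[(G1)] each of $A$ and $C$ generates a Zariski dense subgroup of a maximal torus;
\item[(G2)] in an eigenbasis of $A$, the entries of $B$ satisfy $b_{ij}\neq0$ for $i\neq j$, and $b_{ij}b_{jl}b_{li}\neq b_{il}b_{lj}b_{ji}$ for distinct $i,j,l$;
\item[(G3)] in an eigenbasis of $C$, the off-diagonal entries of $A$ are nonzero, and its diagonal entries are not all equal.
\end{enumerate}
\end{definition}

\begin{lemma}\label{generic}
All pairs outside a countable union of proper closed subvarieties of $\SL_r^2$ are generic.
\end{lemma}

\begin{proof}
This is clear for (G2), and holds for (G1) because the commutator map is dominant. Where $C$ has distinct eigenvalues, both parts of (G3) are Zariski open conditions. So it suffices to show that each holds somewhere.

We have $\tr(C^{-1}A)=\tr A$. If the diagonal entries of $A$ are equal, this forces $\tr A=0$ or $\tr C^{-1}=r$, which fails in general.

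For the off-diagonal entries, let $X$ be a traceless circulant matrix with distinct eigenvalues and nonzero off-diagonal entries. Let $H$ be a traceless diagonal matrix with distinct entries. The powers of $X$ have constant diagonal, so $H$ is orthogonal to the centralizer of $X$ under the trace form. Hence $H=XX'-X'X$ for some traceless $X'$. Take $A=\exp(sX)$ and $B=\exp(sX')$. As $s\to0$ we have $(C-1)/s^2\to H$ and $(A-1)/s\to X$. So the condition holds for small $s\neq0$.
\end{proof}

Fix standard generators $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$ of $\pi_1\Sigma$, and put $\gamma_i=[\alpha_i,\beta_i]$, so that $\gamma_1\cdots\gamma_g=1$.

\begin{proposition}\label{span}
If $(\rho(\alpha_i),\rho(\beta_i))$ is generic for every $i$, then $\rho\in\Rep^\circ$.
\end{proposition}

\begin{proof}
The representation is irreducible by (G1) and (G2). Consider a deformation of $\rho$ over $\C[\epsilon]/(\epsilon^2)$ which changes none of the functions $\tr\rho(\alpha)^j$. It then preserves the characteristic polynomial along every curve. We must show that it is a conjugation.

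We first treat one handle, with generators $\alpha,\beta$ and matrices $A,B$. This step is an infinitesimal form of the reconstruction of a matrix from its principal minors \cite{hl}. Since $A$ has distinct eigenvalues, we may conjugate so that $A$ is diagonal and is not deformed. Let $B+\epsilon B'$ be the deformation of $B$. Each $\beta\alpha^m$ represents a curve, so the characteristic polynomial of $(B+\epsilon B')t$ is independent of $\epsilon$ for $t=A^m$. By (G1) and homogeneity, this holds for every diagonal $t$.

Therefore no principal minor of $B$ is deformed. The minors of size at most three show that $b_{ii}$, $b_{ij}b_{ji}$ and $b_{ij}b_{jl}b_{li}+b_{il}b_{lj}b_{ji}$ are not deformed. Writing $b'_{ij}=c_{ij}b_{ij}$ for $i\neq j$, we get
$$b'_{ii}=0,\qquad c_{ij}+c_{ji}=0,\qquad(c_{ij}+c_{jl}+c_{li})(b_{ij}b_{jl}b_{li}-b_{il}b_{lj}b_{ji})=0.$$
By (G2), there are numbers $h_i$ with $c_{ij}=h_i-h_j$. Thus the deformation of $B$ is a conjugation by a diagonal matrix, which fixes $A$.

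Returning to the original deformation, we have shown that on the $i$-th handle it is conjugation by $1+\epsilon x_i$, with $x_i$ traceless. Fix $i<j$, and put $x=x_i-x_j$. The element $\alpha_i\alpha_j$ represents a curve. Applying Dehn twists along $\gamma_i$ and $\gamma_j$, so does
$$(\gamma_i^m\alpha_i\gamma_i^{-m})(\gamma_j^{m'}\alpha_j\gamma_j^{-m'})$$
for all $m,m'\in\Z$. If $W$ and $W'$ are the images under $\rho$ of the two factors, the invariance of the trace says that
\begin{equation}\label{eq:glue}
\tr\bigl((xW-Wx)W'\bigr)=0.
\end{equation}
Let $V_i\subseteq M_r(\C)$ be the span of the identity and the matrices $\rho(\gamma_i^m\alpha_i\gamma_i^{-m})$. Then \eqref{eq:glue} holds for all $W\in V_i$ and $W'\in V_j$.

By (G1), the space $V_i$ is invariant under conjugation by the maximal torus containing $\rho(\gamma_i)$. By (G3), in an eigenbasis of that torus, it contains all off-diagonal matrices and a two-dimensional space of diagonal ones. So $V_i$ and $V_j$ have codimension at most $r-2$. Now \eqref{eq:glue} shows that $\ad x$ has rank at most $2r-4$. For a nonscalar matrix this rank is at least $2r-2$. Hence $x=0$, and all the $x_i$ are equal.
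\end{proof}

\subsection{Proofs of Theorems \ref{theorem1} and \ref{theorem3}}

\begin{proof}[Proof of Theorem \ref{theorem1}]
In the free group $F_3$ on $x,y,z$ we have
$$[x,y][y,x]=1\qquad\text{and}\qquad[x,y]\,[yxy^{-1},yzy^{-1}]\,[yz,x]=1.$$
Writing $g$ as a sum of twos and threes, we obtain a homomorphism $\pi_1\Sigma\to F_3$ which sends each pair $(\alpha_i,\beta_i)$ to part of a basis. Every representation factoring through it lies in $Y$, since $\SL_r(\Ocal_K)$ is dense in $\SL_r(\C)$. By Lemma \ref{generic} and Proposition \ref{span}, a very general such representation lies in $\Rep^\circ$.

As $\Rep$ is irreducible, $\Rep^\circ(\C)$ is connected and dense in $\Rep(\C)$. Proposition \ref{clopen} now gives $Y=\Rep(\C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem3}]
We have just seen that $\Rep^\circ$ is nonempty. The absolutely irreducible real representations are smooth real points of the irreducible variety $\Rep$, so $\Rep^\circ(\R)$ is dense among them. Being semialgebraic, $\Rep^\circ(\R)$ has finitely many connected components.

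Let $V$ be the reduced closure of the generic fibre in the scheme $\Rep$ over $\Ocal_{K_0}$. The trivial representation is a section of $V$, so Theorem \ref{mbthm} applies. Taking a compositum, we find a number field $K$ with $K_0\subseteq K\subset\R$ such that $\Rep(\Ocal_K)$ meets every component of $\Rep^\circ(\R)$. This field has at least as many complex places as $K_0$. We conclude by Proposition \ref{clopen}, with $K$ in place of $K_0$.
\end{proof}

\section{Failure of descent}\label{sect:4}
In this section $r=2$, and $\Sigma$ and $k$ are as in Theorem \ref{theorem2}. We first estimate the traces of multicurves after a large twist along a pants decomposition. We then prove two lemmas which count parameters, and finally construct the required integral point by two rounds of twisting. All norms on $\R^e$ are $\ell^1$-norms.

\subsection{Traces of multicurves}
Let $P$ be as in Section \ref{sect:dt}. Following \cite{whang2}, call $\rho\in X_k(\C)$ \emph{perfect} for $P$ if $\tr\rho(a_j)\neq\pm2$ for all $j$ and $\rho$ is irreducible on every pair of pants. This is the nonvanishing of a regular function $\Delta_P$: the product of the functions $\tr_{a_j}^2-4$ and of the expressions $x^2+y^2+z^2-xyz-4$ in the boundary traces of the pants. As $(g,n,k)\neq(1,1,2)$, this is a nonzero polynomial in the $\tr_{a_j}$. Gluing irreducible representations of the pants, we see that $\Delta_P$ is not identically zero on $X_k$.

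Let $\rho$ be perfect for $P$. On the $j$-th annulus choose an eigenbasis for the monodromy, with eigenvalues $\lambda_j,\lambda_j^{-1}$. For $z\in(\C^\times)^d$, let $\rho^z$ be the twist by the matrices $\operatorname{diag}(z_j,z_j^{-1})$. In $\rho^z$, transport along a strand with $\tau$ turns is
$$\operatorname{diag}\bigl(z_j\lambda_j^\tau,(z_j\lambda_j^\tau)^{-1}\bigr)$$
in one direction, and its inverse in the other. Transport along arcs is independent of $z$.

Let $\varepsilon\in\{\pm1\}^d$. On a boundary circle of the $j$-th annulus, call an eigenline \emph{dominant} if transport across the annulus, towards this circle, acts on it by $(z_j\lambda_j^\tau)^{\varepsilon_j}$.

\begin{lemma}\label{corner}
Let $\rho$ be perfect for $P$.
\begin{enumerate}
\item For any $\varepsilon$, transport along a standard arc does not carry the dominant line at one end to the dominant line at the other.
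\item If $w$ is a curve with coordinates $(m,t)$ and $m\neq0$, then $\tr_w(\rho^z)$ is a Laurent polynomial in $z$ of degree at most $m_j$ in $z_j$. The coefficient of $\prod z_j^{m_j}$ is nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) failed, two loops generating the fundamental group of the pair of pants would have a common eigenline.

For (2), write the monodromy of $w$ as a product of the matrices of its strands and arcs, and expand the trace. There is one term for each choice of an eigenline on every strand. The monomial $\prod z_j^{m_j}$ arises only from the choice of dominant lines for $\varepsilon=(1,\dots,1)$, taken in the direction of transport. The line \emph{not} chosen on the strand by which $w$ leaves a pair of pants is the dominant line of the circle through which it leaves. So the matrix entry contributed by each arc is nonzero, by (1).
\end{proof}

Assume now that $\ell_j=\log|\lambda_j|\geq1$ for all $j$, and put $y_j=\log|z_j|$. Call a multicurve with coordinates $(m,t)$ \emph{admissible} if
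$$|y_j+\ell_jt_j/m_j|\geq\|y\|^{1/2}\qquad\text{whenever }m_j>0.$$
In this case let $\varepsilon_j$ be the sign of $y_j+\ell_jt_j/m_j$, with $\varepsilon_j=1$ if $m_j=0$, and put
$$p(w)=(\varepsilon_jm_j)_j,\qquad q(w)=(\varepsilon_jt_j)_j.$$
These two vectors determine $w$.

The main term of $\log|\tr_w(\rho^z)|$ is $\langle y,p(w)\rangle+\langle\ell,q(w)\rangle$. An error bound proportional to the size of $w$ would not be enough, because we shall compare very long multicurves which are nearly parallel. We show instead that the error is Lipschitz in the coordinates. The counting of patterns in the proof is in the spirit of the work of Thurston and Bonahon on length functions \cite{bonahon}.

\begin{proposition}\label{estimate}
There is a constant $C(\rho)$ with the following property. Suppose $\|y\|\geq C(\rho)$. Let $w,w'$ be admissible multicurves with at most $b$ components each, and put $\Delta p=p(w)-p(w')$ and $\Delta q=q(w)-q(w')$. Then $\tr_w(\rho^z)$ and $\tr_{w'}(\rho^z)$ are nonzero, and
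$$\left|\,\log\left|\frac{\tr_w(\rho^z)}{\tr_{w'}(\rho^z)}\right|-\langle y,\Delta p\rangle-\langle\ell,\Delta q\rangle\right|\leq C(\rho)\|\Delta p\|+\|\Delta q\|+2b.$$
\end{proposition}

\begin{proof}
Constants $C$ and $M\geq1$ below depend only on $\rho$ and the chosen bases, and $\|y\|$ is large in terms of them. By (D2), for each strand in the $j$-th annulus, the number $y_j+\tau\ell_j$ has sign $\varepsilon_j$ and absolute value at least $\|y\|^{1/2}-\ell_j$.

\emph{Step 1: the trace of one component.} Consider an oriented component with $J\geq1$ strands. On each strand, order the eigenbasis so that transport against the orientation is $x_\nu\operatorname{diag}(1,\eta_\nu)$, where
$$|x_\nu|=e^{|y_j+\tau_\nu\ell_j|},\qquad\eta_\nu=x_\nu^{-2}.$$
As in Lemma \ref{corner}, the matrix of the arc preceding the $\nu$-th strand has a nonzero upper left entry $d_\nu$. The trace of the component is therefore
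$$\Bigl(\prod_\nu d_\nu x_\nu\Bigr)\tr(M_1\cdots M_J),\qquad M_\nu=\begin{bmatrix}1&b_\nu\\c_\nu&e_\nu\end{bmatrix}\begin{bmatrix}1&0\\0&\eta_\nu\end{bmatrix}.$$
The numbers $d_\nu,b_\nu,c_\nu,e_\nu$ range over a finite set independent of $z$. We may thus assume that they, and $d_\nu^{-1}$, are bounded by $M$. We have
$$M_\nu\begin{bmatrix}1\\u\end{bmatrix}=(1+b_\nu\eta_\nu u)\begin{bmatrix}1\\h_\nu(u)\end{bmatrix},\qquad h_\nu(u)=\frac{c_\nu+e_\nu\eta_\nu u}{1+b_\nu\eta_\nu u}.$$
Each $h_\nu$ maps the disc $|u|\leq2M$ to itself, with $|h_\nu'|\leq C|\eta_\nu|\leq1/2$. So there is a unique $J$-periodic sequence in the disc with $u_\nu=h_\nu(u_{\nu+1})$. One eigenvalue of $M_1\cdots M_J$ is $\prod(1+b_\nu\eta_\nu u_{\nu+1})$. The ratio of the other to it is the derivative of $h_1\circ\dots\circ h_J$ at $u_1$. Hence the trace is nonzero, and
$$\Bigl|\log|\tr(M_1\cdots M_J)|-\sum_{\nu=1}^J\log|1+b_\nu\eta_\nu u_{\nu+1}|\Bigr|\leq1.$$

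\emph{Step 2: expansion in patterns.} A \emph{pattern} $\omega$ of length $l\geq0$ is an alternating sequence of $l+1$ oriented standard arcs and $l$ strands. It records the number of turns of each strand, and the signs $\varepsilon_j$ at both ends of each arc. Let $N_\omega(w)$ be the number of oriented arcs of $w$ such that the path along $w$ beginning with that arc follows $\omega$. The path may go around a component more than once.

For a pattern of length $0$, let $f_\omega=\log|d_1|$. For $l\geq1$, the number
$$f^{(l)}=\log|1+b_1\eta_1\cdot(h_2\circ\dots\circ h_{l+1})(0)|$$
depends only on the pattern of length $l$ beginning with the first arc, because $h_{l+1}(0)=c_{l+1}$. It tends to $\log|1+b_1\eta_1u_2|$ as $l\to\infty$. Put $f^{(0)}=0$ and $f_\omega=f^{(l)}-f^{(l-1)}$. The bound on the derivatives gives
\begin{equation}\label{eq:weight}
|f_\omega|\leq\prod_{\nu=1}^lC|\eta_\nu|\qquad(l\geq1).
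\end{equation}
Sum Step 1 over the components, averaging the two orientations. A component parallel to $a_j$ contributes $\ell_j$, with an error of at most $1$. By (D2), we obtain
\begin{equation}\label{eq:expansion}
\Bigl|\log|\tr_w(\rho^z)|-\langle y,p(w)\rangle-\langle\ell,q(w)\rangle-\frac12\sum_\omega N_\omega(w)f_\omega\Bigr|\leq b.
\end{equation}

\emph{Step 3: comparing the counts.} Let $\omega$ be a pattern of length $l$ occurring in $w$ or $w'$. We claim that $|N_\omega(w)-N_\omega(w')|$ is at most $C\|\Delta p\|$ if $l=0$, and otherwise at most
\begin{equation}\label{eq:count}
C\sum_{\nu=1}^l(1+|\tau_\nu|)\cdot(\|\Delta p\|+\|\Delta q\|).
\end{equation}
Let $(m',t')$ be the coordinates of $w'$. Suppose first that $\omega$ touches an annulus, say the $j$-th, which one of the multicurves does not cross or at which their signs differ. Then both counts are at most $m_j+m_j'=|\Delta p_j|$, and the claim holds.

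Otherwise the signs agree wherever $\omega$ goes, and $|t_j-t_j'|=|\Delta q_j|$ on the annuli concerned. By (D1) and (D2), the starting positions of the paths following $\omega$ are the integers in an intersection of intervals. Each end of each interval is a signed sum of at most $l+2$ uniformly Lipschitz functions of $m$ and of some of the $l$ numbers $t_j-\tau_\nu m_j$. The size of the intersection changes by at most twice the largest change in these ends. Since $\|m-m'\|\leq\|\Delta p\|$, the claim follows.

\emph{Step 4: conclusion.} At most four values of $\tau$ occur in a given annulus for $w$ and $w'$ together. So at most $C^{l}$ patterns of length $l\geq1$ occur. Since $\ell_j\geq1$, we have $|\tau_\nu|\leq\|y\|+|y_j+\tau_\nu\ell_j|$, and hence
$$(1+|\tau_\nu|)|\eta_\nu|\leq\kappa:=C(1+\|y\|)e^{-\|y\|^{1/2}}.$$
By \eqref{eq:weight} and \eqref{eq:count}, the patterns of positive length contribute at most
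$$\sum_{l\geq1}(C\kappa)^l\cdot(\|\Delta p\|+\|\Delta q\|)$$
to $\sum_\omega|N_\omega(w)-N_\omega(w')|\,|f_\omega|$. The series is at most $1$ when $\|y\|$ is large. The patterns of length $0$ contribute at most $C\|\Delta p\|$. Subtracting the estimates \eqref{eq:expansion} for $w$ and $w'$ completes the proof.
\end{proof}

\subsection{Counting parameters}
Recall the curves $c_1,\dots,c_h$ of Section \ref{sect:dt}. The point of the next lemma is that its bound is independent of $W$.

\begin{lemma}\label{parameters}
Let $W$ be a finite set of multicurves. As $\phi$ ranges over $\Gamma$, the tuple of coordinates of the multicurves $(\phi w)_{w\in W}$ stays in a semialgebraic subset of $(\R^{2d})^W$ of dimension at most $2dh$.
\end{lemma}

\begin{proof}
The coordinates of $\phi w$ are a fixed semialgebraic function of the $h$ numbers $i(\phi w,c_l)=i(w,\phi^{-1}c_l)$. For fixed $w$, the latter is a piecewise linear function of the coordinates of $\phi^{-1}c_l$. So the whole tuple is a semialgebraic function of the $2dh$ coordinates of $\phi^{-1}c_1,\dots,\phi^{-1}c_h$.
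\end{proof}

\begin{lemma}\label{avoid}
Let $S$ be a nonempty semialgebraic set of dimension less than $s$, and let $\mathcal V$ be a finite set of semialgebraic maps $S\to\R^e$. Every nonempty open subset of $(\R^e)^s$ contains a nonempty open set $U$ for which there is $\delta>0$ with the following property. For all $(x_1,\dots,x_s)\in U$ and $\sigma\in S$, there is an index $i$ such that
$$|\langle v(\sigma),x_i\rangle|\geq\delta\|v(\sigma)\|\qquad\text{for all }v\in\mathcal V.$$
\end{lemma}

\begin{proof}
Rescale every nonzero $v(\sigma)$ to have norm one. Let $\mathcal A$ be the closure of the set of resulting tuples $a=(a_v)_{v\in\mathcal V}$. It is a compact semialgebraic set of dimension less than $s$, and each $a_v$ is zero or has norm one. The function
$$\mu(x)=\min_{a\in\mathcal A}\ \max_{i}\ \min_{v:\,a_v\neq0}|\langle a_v,x_i\rangle|$$
is continuous, where an empty minimum is taken to be $1$.

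If $\mu(x)=0$, then for some $a\in\mathcal A$ every $x_i$ lies in a finite union of hyperplanes determined by $a$. So the zero set of $\mu$ is semialgebraic of dimension at most $\dim\mathcal A+s(e-1)<se$. It is therefore nowhere dense, and we take for $U$ a small neighborhood of a point where $\mu>0$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem2}}
\subsubsection{Choice of the field}
Fix a pants decomposition $P=a_1\sqcup\dots\sqcup a_d$. We construct a second one, $Q=b_1\sqcup\dots\sqcup b_d$, by replacing the curves one at a time. Namely, let $b_j$ be a curve which crosses $a_j$ and is disjoint from $b_1,\dots,b_{j-1},a_{j+1},\dots,a_d$. The matrix $I=(i(a_j,b_l))_{j,l}$ is triangular with positive diagonal, hence invertible.

By \cite[Theorem 1.1.2]{cl}, the integral points of $X_k$ over some number field are Zariski dense. So one of them satisfies $\Delta_P\Delta_Q\neq0$. It is the character of an irreducible representation over a number field. Since the traces are integral, this representation preserves a lattice, which becomes free after a finite extension. We thus obtain $\rho_0:\pi_1\Sigma\to\SL_2(\Ocal_K)$, perfect for both $P$ and $Q$.

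Put $s=2dh+3$. Enlarge $K$ so that it has more than $s$ complex places, and let $\iota_1,\dots,\iota_s:K\to\C$ define $s$ of them. We shall show that this field $K$ satisfies the theorem.

We first record the supply of units. Let $A\in\SL_2(\Ocal_K)$ have trace different from $\pm2$, and choose an eigenline of each $\iota_i(A)$. For $z\in\Ocal_K[A]$ of determinant one, let $z^{(i)}$ be the eigenvalue of $\iota_i(z)$ on that line. Then
\begin{equation}\label{eq:supply}
\text{the vectors $(\log|z^{(i)}|)_{i=1}^s$ include a lattice in $\R^s$.}
\end{equation}
Indeed, $K[A]$ is $K\times K$ or a quadratic extension of $K$. It has two places above each $\iota_i$, and further archimedean places besides. By Dirichlet's theorem, the logarithms of its units $u$ at these $2s$ places span $\R^{2s}$. We take for $z$ a power of $u/\bar u$ lying in $\Ocal_K[A]$, where $\bar u$ is the conjugate over $K$.

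\subsubsection{The subvariety}
Let $Z\subset X_k$ be a proper closed subvariety. There is a nonzero regular function over $K$ which vanishes on $Z\cap X_k(K)$. Write it as
$$G=\sum_{w\in W}c_w\tr_w,\qquad c_w\in K^\times,$$
where $W$ is a nonempty finite set of multicurves. Let $b$ bound their numbers of components. It suffices to find $\rho\in X_k(\Ocal_K)$ such that
\begin{equation}\label{eq:goal}
\sum_{w\in W}c_w\tr_{\phi w}(\rho)\neq0\qquad\text{for every }\phi\in\Gamma.
\end{equation}

Let $S$ be the product of the set given by Lemma \ref{parameters} with the set of pairs $(T,L)$ of positive real numbers. Then $\dim S<s$. A point of $S$ consists of $T$, $L$, and coordinates $(m^w,t^w)$ for each $w\in W$. Let $\mathcal V$ consist of the following maps from $S$ to $\R^d\times\R^d$:
\begin{enumerate}
\item[(a)] $(Tm_j^we_j,\ Lt_j^we_j)$, for $w\in W$ and $1\leq j\leq d$, where $e_j$ is the standard basis vector;
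\item[(b)] $\bigl(T(\varepsilon m^w-\varepsilon'm^{w'}),\ L(\varepsilon t^w-\varepsilon't^{w'})\bigr)$, for $w,w'\in W$ and $\varepsilon,\varepsilon'\in\{\pm1\}^d$, the signs acting coordinatewise.
\end{enumerate}
Apply Lemma \ref{avoid} inside the open set of tuples $(\xi_i,I\theta_i)_{i=1}^s$ with $\xi_i,\theta_i\in\R_{>0}^d$. We obtain $U$ and $\delta$. Fix a point $(\xi_i,I\theta_i)_i$ of $U$ for which the coordinates of $\theta_1$ are linearly independent over $\Q$.

\subsubsection{Twisting along $Q$}
Let $L$ be large. By \eqref{eq:supply}, we can twist $\rho_0$ along the curves of $Q$ by units whose logarithms at $\iota_i$ form the vector $L\theta_i+O(1)$, for all $i$ simultaneously. Call the result $\rho_1$. By Lemma \ref{corner}(2) applied to $Q$,
$$\log|\iota_i\tr\rho_1(a_j)|=L(I\theta_i)_j+O(1).$$
Let $\ell^{(i)}_j$ be the logarithm of the larger absolute value of an eigenvalue of $\iota_i\rho_1(a_j)$. Then $\ell^{(i)}/L\to I\theta_i$ as $L\to\infty$.

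On the twists of $\iota_1\rho_0$ along $Q$, the function $\Delta_P$ is a Laurent polynomial in the twist parameters. It is nonzero because $\rho_0$ is perfect for $P$. By the choice of $\theta_1$, one of its monomials dominates as $L\to\infty$. So $\rho_1$ is perfect for $P$ when $L$ is large.

We fix $L$ and $\rho_1$ so that this holds, all $\ell_j^{(i)}\geq1$, the tuple $(\xi_i,\ell^{(i)}/L)_i$ lies in $U$, and
\begin{equation}\label{eq:L}
e^{\delta L-1-2b}>|W|\cdot\max_{i,w,w'}|\iota_i(c_w/c_{w'})|.
\end{equation}
Let $C$ be the largest of the constants $C(\iota_i\rho_1)$ of Proposition \ref{estimate}.

\subsubsection{Twisting along $P$}
By \eqref{eq:supply} again, we can twist $\rho_1$ along the curves of $P$ by units whose logarithms at $\iota_i$ form a vector $y^{(i)}=T\xi_i+O(1)$. Call the result $\rho$. It takes values in $\SL_2(\Ocal_K)$ and has boundary traces $k$. We fix $T$ so large that $(y^{(i)}/T,\ell^{(i)}/L)_i\in U$ and, for every $i$,
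$$\|y^{(i)}\|\geq C,\qquad\delta T\geq\|y^{(i)}\|^{1/2},\qquad\delta T-C\geq\delta L-1.$$

Now let $\phi\in\Gamma$. The coordinates of the multicurves $\phi w$, together with $(T,L)$, give a point of $S$. Let $i$ be the index provided by Lemma \ref{avoid}, and write $y=y^{(i)}$ and $\ell=\ell^{(i)}$. The maps (a) give
$$|y_jm_j^w+\ell_jt_j^w|\geq\delta Tm_j^w,$$
so every $\phi w$ is admissible. In particular, its trace under $\rho$ is nonzero.

For distinct $w,w'\in W$, form $\Delta p$ and $\Delta q$ for the pair $\phi w,\phi w'$. These are integer vectors, not both zero. The maps (b) give
$$|\langle y,\Delta p\rangle+\langle\ell,\Delta q\rangle|\geq\delta T\|\Delta p\|+\delta L\|\Delta q\|.$$
By Proposition \ref{estimate}, it follows that
$$\left|\,\log\left|\frac{\iota_i\tr_{\phi w}(\rho)}{\iota_i\tr_{\phi w'}(\rho)}\right|\,\right|\geq(\delta T-C)\|\Delta p\|+(\delta L-1)\|\Delta q\|-2b\geq\delta L-1-2b.$$
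In view of \eqref{eq:L}, the term of the sum in \eqref{eq:goal} whose trace is largest at $\iota_i$ exceeds, in absolute value, all the other terms together. So the sum is nonzero. Since $\phi$ was arbitrary, this proves \eqref{eq:goal}, and with it Theorem \ref{theorem2}. \qed

\end{document}
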